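\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\V}{\operatorname{var}}
\newcommand{\CV}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{An infrared bound for a class of Gibbs particle processes\\
and a critical point of the Widom--Rowlinson model}
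\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the Widom--Rowlinson (area-interaction) process in $\R^d$, $d\ge3$,
and its extension to isotropic random particles and soft potentials. We prove an
infrared bound at every activity and every temperature. In the minimal and
maximal Gibbs states, and in all their limits, the integral of the truncated
pair correlation function over a ball of radius $r$ is $O(r^2)$. For spherical
particles the function itself is $O(|x|^{2-d})$. Correlation functions of all
orders satisfy corresponding bounds. The proof does not use reflection
positivity. It rests on the fact that the FKG inequality survives a noisy
observation of the process along a hyperplane. It follows that a coexistence
curve cannot end at a point with just two pure phases, and that the
Widom--Rowlinson model has a critical point in every dimension $d\ge 3$, in the
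sense that coexisting phases merge while the correlation length diverges.
\end{abstract}

\section{Introduction}

The limit theory of Gibbs point and particle processes is built on the decay of
their correlations. Schreiber and Yukich~\cite{SY} established exponential decay
at small activity, and Bene\v{s}, Hofer-Temmel, Last and
Ve\v{c}e\v{r}a~\cite{BHLV} treated particle processes up to the percolation
threshold of a dominating Boolean model. Since then, uniqueness and mixing have
been obtained in larger regions by means of random connection
models~\cite{BL,HOS}, recursions~\cite{MP} and spectral gaps~\cite{GJMPPS}. All
these conditions exclude a phase transition. They leave open how correlations
behave where the transition sets in.

On the lattice, the basic answer to that question is the \emph{infrared bound}
of Fr\"ohlich, Simon and Spencer~\cite{FSS}. Together with the monotonicity
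from~\cite{MMS}, it shows that the truncated two-point function of the
nearest-neighbour Ising model is $O(|x|^{2-d})$ at every temperature, including
the critical one. It is a key input to the proof that the Ising transition in
three dimensions is continuous~\cite{ADS}. Its proof uses reflection positivity,
which is not known for the processes studied here: particles interact across any
hyperplane, and no layer of particles lies in it. The other standard route, the
lace expansion~\cite{Sakai}, needs a small parameter and, for interactions of
finite range, more than four dimensions.

In this paper we prove an infrared bound for the standard continuum model with a
phase transition, that of Widom and Rowlinson~\cite{WR}. Its energy is the volume
of a union of congruent balls, and its parameters are an activity $\lambda$ and
an inverse temperature $\beta$. Equivalently, it is one component of a mixture of
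two species with a non-negative pair potential of finite range. Non-uniqueness for
large $\lambda=\beta$ was proved in~\cite{Ruelle,CCK}, and the phase diagram for
large $\beta$ was determined in~\cite{DH}. Simulations show a critical point at
intermediate parameters~\cite{JGMC}, but we know of no proof of its existence in
three dimensions, and of no rate of decorrelation that is valid there. For
$d\ge3$ we show that the correlation functions satisfy
\begin{equation*}
 0\le\rho_2(x,y)-\rho_1(x)\rho_1(y)\le C\,|x-y|^{2-d}
\end{equation*}
in the minimal and the maximal Gibbs state, for all $\lambda,\beta>0$. The
constant is locally uniform in the parameters, so the bound passes to all limits
of these states. An integrated version holds for isotropic particles of random
shape.

Our method is to observe the process, very noisily, at well separated points of a
hyperplane. The observation is invariant under reflection in the hyperplane. We
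show that, given the observation, the process away from the hyperplane still
satisfies the FKG inequality. These two facts yield a doubling inequality for the
fluctuations of averages over parallel hyperplanes, and isotropy turns it into
the infrared bound.

Section~\ref{sec_prel} introduces the model and its phases. In
Section~\ref{sec_ir} we prove a strict FKG inequality
(Lemma~\ref{lem_strict}), the doubling inequality
(Proposition~\ref{prop_doubling}) and our main result, the infrared bound
(Theorem~\ref{thm_ir}).

Section~\ref{sec_appl} contains the consequences.
Corollary~\ref{cor_U} bounds the variance of $U$-statistics at all parameters.
Theorem~\ref{thm_stable} shows, without any small parameter, that the coexistence
of two phases persists when the temperature is changed.
Theorem~\ref{thm_critical} provides the critical point. There, either the Gibbs
state is unique and the influence of the boundary decays at most polynomially
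fast, or a continuum of phases with slowly decaying correlations coexist. We
expect the first alternative, but we do not rule out the second.

\section{Preliminaries}
\label{sec_prel}

\subsection{Particle processes}

Throughout, $d\ge3$. We write $|W|$ for the volume of a Borel set $W\subset\R^d$
and $W^R$ for the set of points within distance $R$ of $W$. The closed ball with
centre $x$ and radius $r$ is $B(x,r)$, and $B_r:=B(0,r)$.

Let $\cC$ be the space of non-empty compact subsets of $\R^d$, called particles,
and let $z(K)$ be the circumcentre of $K\in\cC$. A \emph{configuration} is a simple
counting measure $\xi$ on $\cC$ such that $N_W(\xi):=\xi(z^{-1}(W))$ is finite for
bounded $W$. Its restriction to $z^{-1}(W)$ is $\xi_W$. A function is
\emph{$W$-local} if it depends only on $\xi_W$, and \emph{local} if this holds for
some bounded $W$. It is \emph{increasing} if adding a particle cannot decrease it.
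All sets and functions are assumed measurable, and $\Xi$ denotes a random
configuration.

We fix two probability measures $\BQ,\BQ'$ on $\{K\mid z(K)=0\}$, both invariant
under the orthogonal group. Put
\begin{equation*}
 \mu:=\iint\I\{K+x\in\cdot\}\,\BQ(\dd K)\,\dd x,
\end{equation*}
and define $\mu'$ from $\BQ'$ in the same way. Given $\lambda>0$, let $\Pi_W$ be
the distribution of the Poisson process on $z^{-1}(W)$ with intensity measure
$\lambda\mu$.

\subsection{Widom--Rowlinson particle processes}

Let $\varphi\colon\cC\times\cC\to[0,\infty]$ be invariant under the simultaneous
action of any isometry on its two arguments. We assume that there are
$r_0,R,\varphi_0\in(0,\infty)$ such that
\begin{equation}\label{eq_phi}
 \varphi(K,L)=0\ \text{ if }|z(K)-z(L)|>R,\qquad
 \varphi(K,L)\ge\varphi_0\ \text{ if }|z(K)-z(L)|\le2r_0.
\end{equation}
For $b\colon\cC\to[0,1]$, which will encode a boundary condition, put
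\begin{equation*}
 u(L,\xi):=\exp\Bigl[-\int\varphi(K,L)\,\xi(\dd K)\Bigr],\qquad
 H_b(\xi):=\int b(L)\bigl(1-u(L,\xi)\bigr)\,\mu'(\dd L).
\end{equation*}
For $\lambda,\beta>0$ and bounded $W$, let $P_W^b$ be the probability measure
proportional to $e^{-\beta H_b}\Pi_W$. Its Papangelou intensity relative to
$\lambda\mu$ is
\begin{equation*}
 \kappa^b(K,\xi):=\exp\Bigl[-\beta\int b(L)\,u(L,\xi)
 \bigl(1-e^{-\varphi(K,L)}\bigr)\,\mu'(\dd L)\Bigr].
\end{equation*}
This function is increasing and $B(z(K),2R)$-local in $\xi$, decreasing in $b$ and
$\beta$, and takes values in $[e^{-\beta|B_R|},1]$. We write $\kappa$ for the case
$b\equiv1$.

We have $H_b(\xi+\chi)=H_b(\chi)+H_{b\,u(\cdot,\chi)}(\xi)$. Hence, for $U\subset W$,
\begin{equation}\label{eq_cond}
 P_W^b(\Xi_U\in\cdot\mid\Xi_{W\setminus U}=\chi)=P_U^{b\,u(\cdot,\chi)}.
\end{equation}
Since $0\le H_b\le|W^R|$ on configurations in $W$, we also get
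\begin{equation}\label{eq_density}
 e^{-\beta|W^R|}\le\frac{\dd P^b_W}{\dd\Pi_W}\le e^{\beta|W^R|},\qquad
 P_W^b(\Xi_U=0)\ge e^{-\lambda|U|}.
\end{equation}

\begin{definition}\rm
A distribution $P$ is a \emph{Gibbs state} at $(\lambda,\beta)$ if, for each
bounded $U$, the conditional distribution of $\Xi_U$ given $\Xi_{U^c}=\chi$ is
$P_U^{u(\cdot,\chi)}$.
\end{definition}

By the GNZ equation (see~\cite[Section 2.2]{BHLV}), the factorial moment measures
of a Gibbs state have the following densities with respect to $\mu^p$, called
\emph{correlation functions}:
\begin{equation}\label{eq_rho}
 \rho_p(K_1,\dots,K_p):=\lambda^p\,\BE\prod_{i=1}^p
 \kappa(K_i,\Xi+\delta_{K_1}+\dots+\delta_{K_{i-1}}).
\end{equation}
A stationary Gibbs state has intensity $\rho=\int\rho_1\,\dd\BQ$, and its particle
centres have the truncated pair correlation function
\begin{equation*}
 G(x):=\iint\bigl(\rho_2(K,L+x)-\rho_1(K)\rho_1(L)\bigr)\,\BQ(\dd K)\,\BQ(\dd L).
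\end{equation*}

\begin{remark}\label{rem_two}\rm
Take a Poisson process $\xi$ with distribution $\Pi_W$ and an independent Poisson
process $\zeta$ on $z^{-1}(W^R)$ with intensity measure $\beta b\,\mu'$. Weight the
pair by $\exp[-\iint\varphi\,\dd\xi\,\dd\zeta]$ and normalize. The first marginal
is then $P_W^b$. Thus our process is one component of a mixture in which only
unlike particles repel each other. If the two species are bounded and can be told
apart by their shapes, the mixture is an admissible Gibbs particle process in the
sense of~\cite{BHLV}.
\end{remark}

\begin{example}\label{ex_radial}\rm
We call the model \emph{radial} if each species consists of congruent balls,
possibly of radius zero, and $\varphi(K,L)$ is a non-increasing function of
$|z(K)-z(L)|$. The model of~\cite{WR} is the case
$\varphi=\infty\cdot\I\{|z(K)-z(L)|\le R\}$. Every radial model has more than one
Gibbs state when $\lambda=\beta$ is large; see~\cite{Ruelle,CCK} for the hard core
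and~\cite{GH} for general potentials.
\end{example}

\begin{example}\rm
Let $B_{2r_0}\subset K\subset B_R$ for $\BQ$-almost all $K$, let the second species
consist of points, and let $\varphi(K,\{y\})=\infty\cdot\I\{y\in K\}$.
Then~\eqref{eq_phi} holds after a change on irrelevant particles, and $H_1(\xi)$ is
the volume of the union of the particles. This is the area-interaction
process~\cite{BvL} with isotropic random grains.
\end{example}

From now on, positive constants may depend on $d,r_0,R,\varphi_0$ and on
$(\lambda,\beta)$, but they are \emph{uniform for $(\lambda,\beta)$ in compact subsets
of $(0,\infty)^2$}. The value of $C$ may change from line to line.

\subsection{Stochastic domination and phases}

We write $P\preceq P'$ if $\int f\,\dd P\le\int f\,\dd P'$ for all bounded increasing
local $f$. A distribution is \emph{associated} if any two such functions have
non-negative covariance. Products of associated distributions are associated. We
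use the following continuum form of the FKG and Holley inequalities; for the
Widom--Rowlinson model see also~\cite{LM,CCK}.

\begin{lemma}[Georgii and K\"uneth \cite{GK}]\label{lem_GK}
Let $P,P'$ have positive densities $D,D'$ with respect to a Poisson distribution
with finite diffuse intensity measure. If
$D(\xi+\delta_K)/D(\xi)\le D'(\xi'+\delta_K)/D'(\xi')$ whenever $\xi\le\xi'$ and
$K\notin\xi'$, then $P\preceq P'$. If this condition holds with $D'=D$, then $P$ is
associated.
\end{lemma}

In particular, $P_W^b$ is associated, also after $\mu$ is multiplied by a function
with values in $[0,1]$. It is stochastically increasing in $\lambda$ and decreasing
in $b$ and $\beta$.

We write $P_n\to P$ if the expectations of all bounded local functions converge.
Consider Gibbs states, or measures $P_W^b$ with $W\uparrow\R^d$, whose parameters
stay in a compact set. By~\eqref{eq_cond} and~\eqref{eq_density}, their marginals on
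a bounded set $U$ have uniformly bounded densities with respect to a fixed Poisson
distribution. By weak compactness, every such sequence has a convergent
subsequence, and convergence extends to $U$-local functions bounded by a polynomial
in $N_U$. The kernels $P_U^b$ are continuous in $(\lambda,\beta)$ in total variation,
uniformly in $b$. So limits of Gibbs states with convergent parameters are Gibbs
states.

Let $P_W^-:=P_W^1$ and $P_W^+:=P_W^{b_W}$, where $b_W(L):=\I\{\dist(z(L),W^c)>R\}$.
The next lemma is standard; cf.~\cite{CCK,DH}.

\begin{lemma}\label{lem_pm}
\begin{itemize}
\item[\rm(i)] The limits $P^\pm:=\lim_{W\uparrow\R^d}P_W^\pm$ exist. They are
associated, isometry invariant Gibbs states, increasing in $\lambda$ and decreasing
in $\beta$. Every Gibbs state $P$ satisfies $P^-\preceq P\preceq P^+$.
\item[\rm(ii)] If $P\preceq P'$ are stationary with intensities $\rho,\rho'$ and $E$ is
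a $U$-local event, then $|P'(E)-P(E)|\le|U|(\rho'-\rho)$.
\item[\rm(iii)] The intensity $\rho^+$ of $P^+$ is upper semicontinuous in
$(\lambda,\beta)$, and the intensity $\rho^-$ of $P^-$ is lower semicontinuous. If
$\lambda<\lambda'$, then $\rho^+(\lambda,\beta)<\rho^-(\lambda',\beta)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\chi$ is a configuration outside $W$, then $b_W\le u(\cdot,\chi)\le1$.
By~\eqref{eq_cond} and Lemma~\ref{lem_GK}, the marginal on $W$ of any Gibbs state,
and of $P_{W'}^\pm$ for $W'\supset W$, lies between $P_W^-$ and $P_W^+$. So the
expectations of increasing local functions converge monotonically, with limits
that do not depend on the exhausting sequence. All claims follow.

(ii) The functions $N_U\pm\I_E$ are increasing.

(iii) Semicontinuity holds because limits of Gibbs states are Gibbs states. Let $W$
be a large ball and let $Z^\pm:=e^{\lambda|W|}\int e^{-\beta H_b}\,\dd\Pi_W$, with
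$b=b_W$ and $b=1$ respectively. Then $\log Z^+-\log Z^-=o(|W|)$. The derivative of
$\log Z^\pm$ in $\log\lambda$ is the mean of $N_W$ under $P_W^\pm$, which is at least
$\rho^+|W|$ in the first case and at most $\rho^-|W|$ in the second. Integrating, we
find $\rho^+=\rho^-$ for almost every $\lambda$. By~\eqref{eq_rho}, $\rho^\pm/\lambda$
is non-decreasing in $\lambda$, so both functions are strictly increasing. This
gives the last claim.
\end{proof}

\begin{definition}\rm
A \emph{phase} at $(\lambda,\beta)$ is a limit of a sequence $P_n$, where each $P_n$
is $P^+$ or $P^-$ at parameters $(\lambda_n,\beta_n)\to(\lambda,\beta)$.
\end{definition}

The states $P^\pm$ are phases, and every phase is an associated, isometry invariant
Gibbs state. The definition does not prevent a phase from being a non-trivial
mixture of $P^+$ and $P^-$. That this cannot happen is part of
Theorem~\ref{thm_ir}.

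\section{Noisy observations and decorrelation}
\label{sec_ir}

We first show that association is stable under small local perturbations. Then we
apply this to the vacancy field
\begin{equation*}
 a(x):=\I\{\Xi_{B(x,r_0)}=0\},\qquad x\in\R^d,
\end{equation*}
whose covariances control all correlation functions.

\subsection{A strict FKG inequality}

In this subsection $B:=B_{r_0}$, $U:=B_{r_0+R}$ and $T:=z^{-1}(B)$. We let $b$ be any
boundary condition with $b=1$ on $T$.

\begin{lemma}\label{lem_strict}
There is a constant $c_1>0$, independent of $b$, with the following property. If
$f,f'$ are bounded, increasing and $B$-local with $f(0)=f'(0)=0$, then under $P_U^b$
\begin{equation*}
 \BE[ff']\ge(1+c_1)\,\BE f\;\BE f'.
\end{equation*}
\end{lemma}

\begin{proof}
Put $\tau:=e^{-\varphi_0}$ and $c_0:=(1-\tau)e^{-\lambda|B|}$. Let $s$ be the largest
number in $(0,1]$ with $e^{\beta s|B|}-1\le c_0^2/2$, and let $P_0:=P_U^{b-s\I_T}$.
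Then $P_U^b$ is proportional to
\begin{equation*}
 \exp\Bigl[\beta s\int_Tu(L,\xi)\,\mu'(\dd L)\Bigr]P_0(\dd\xi).
\end{equation*}
Expanding the exponential represents $P^b_U$ as a mixture of the probability
measures $P_\zeta$ proportional to $\prod_{L\in\zeta}u(L,\cdot)\,P_0$, where $\zeta$
is a random finite configuration in $T$. Each $P_\zeta$ is associated, since it
arises from $P_0$ by multiplying $\mu$ with a function. The probability $p$ of
$\{\zeta\ne0\}$ satisfies
\begin{equation*}
 \frac p{1-p}=\BE_0\exp\Bigl[\beta s\int_Tu(L,\Xi)\,\mu'(\dd L)\Bigr]-1.
\end{equation*}
By~\eqref{eq_density}, this lies between $e^{-\lambda|U|}(e^{\beta s|B|}-1)$ and
$e^{\beta s|B|}-1$. Hence $p\le c_0^2/2$, and $p$ is bounded below by a positive
constant.

We claim that
\begin{equation}\label{eq_drop}
 \BE_\zeta f\le(1-c_0)\,\BE_0f,\qquad\zeta\ne0.
\end{equation}
Write $N:=N_B$. The function $\tau^N-(1-\tau)\I\{N=0\}$ is decreasing, and $f$
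vanishes on $\{N=0\}$. Association of $P_0$ therefore gives
\begin{equation*}
 \CV_0(f,\tau^N)\le(1-\tau)\CV_0(f,\I\{N=0\})
 =-(1-\tau)P_0(N=0)\,\BE_0f\le-c_0\,\BE_0f.
\end{equation*}
So $f$ has mean at most $(1-c_0)\BE_0f$ under the probability measure proportional
to $\tau^NP_0$. This measure is associated. By~\eqref{eq_phi}, $P_\zeta$ has a
decreasing density with respect to it when $\zeta\ne0$. This
proves~\eqref{eq_drop}.

Thus $\BE_\zeta f=(1-X)\BE_0f$ and $\BE_\zeta f'=(1-X')\BE_0f'$, where the random
variables $X,X'$ vanish on $\{\zeta=0\}$ and lie in $[c_0,1]$ otherwise. Using the
association of each $P_\zeta$, we obtain
\begin{equation*}
 \CV(f,f')\ge\CV(X,X')\,\BE_0f\,\BE_0f'\ge(c_0^2p-p^2)\,\BE_0f\,\BE_0f'
 \ge\tfrac12c_0^2p\;\BE f\,\BE f'.\qedhere
\end{equation*}
\end{proof}

The lemma fails for a Poisson process, as one sees by letting $f$ and $f'$ depend
on disjoint parts of $B$. We now fix a constant $\eta\in(0,1)$ with
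$(1-\eta)^2(1+c_1)\ge(1+\eta)^2$.

\begin{lemma}\label{lem_perturb}
If $\ell$ is $B$-local and $|\ell-1|\le\eta$, then the probability measure
proportional to $\ell\,P_U^b$ is associated.
\end{lemma}

\begin{proof}
The factor $\ell$ does not affect the conditional distribution given $\Xi_B$.
By~\eqref{eq_cond}, that distribution is associated and stochastically increasing in
$\Xi_B$. So it suffices to consider bounded increasing $B$-local functions $f,f'$.
Subtracting constants, we may assume $f(0)=f'(0)=0$, so that $f,f'\ge0$. By
Lemma~\ref{lem_strict}, under $P_U^b$,
\begin{equation*}
 \BE[\ell ff']\,\BE\ell\ge(1-\eta)^2(1+c_1)\BE f\,\BE f'
 \ge(1+\eta)^2\,\BE f\,\BE f'\ge\BE[\ell f]\,\BE[\ell f'].\qedhere
\end{equation*}
\end{proof}

\subsection{Observing a hyperplane}

The perturbation of Lemma~\ref{lem_perturb} can be applied at any number of
separated places at once, with the same $\eta$. Put $r_1:=2r_0+4R$.

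\begin{lemma}\label{lem_posterior}
Let $x_1,\dots,x_m$ have mutual distances larger than $r_1$, let
$U:=\bigcup_iB(x_i,r_0+R)$, and let $W$ be a ball containing $U^{2R}$ in its
interior. For $\varepsilon_1,\dots,\varepsilon_m\in\{-1,1\}$, let $\tilde P$ be the
probability measure proportional to
$\prod_i(1+\eta\varepsilon_ia(x_i))\,P_W^\pm$. Then the distribution of
$\Xi_{W\setminus U}$ under $\tilde P$ is associated.
\end{lemma}

\begin{proof}
Write $P_W^\pm=P_W^b$, and let $\tilde P_\chi$ be the conditional distribution of
$\Xi_U$ given $\Xi_{W\setminus U}=\chi$. The balls that make up $U$ are more than $2R$
apart. So $\tilde P_\chi$ is the product of the measures proportional to
\begin{equation*}
 (1+\eta\varepsilon_ia(x_i))\,P_{B(x_i,r_0+R)}^{b\,u(\cdot,\chi)},\qquad i=1,\dots,m.
\end{equation*}
We have $b\,u(\cdot,\chi)=1$ on $z^{-1}(B(x_i,r_0))$. By Lemma~\ref{lem_perturb},
each factor is associated, and hence so is $\tilde P_\chi$.

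Let $D>0$ be the density of $\Xi_{W\setminus U}$ with respect to
$\Pi_{W\setminus U}$. Then
\begin{equation*}
 \frac{D(\chi+\delta_K)}{D(\chi)}=\int\kappa^b(K,\xi+\chi)\,\tilde P_\chi(\dd\xi).
\end{equation*}
The density of $\tilde P_{\chi+\delta_{K'}}$ with respect to $\tilde P_\chi$ is
proportional to the increasing function $\xi\mapsto\kappa^b(K',\xi+\chi)$. By
association, $\tilde P_\chi\preceq\tilde P_{\chi+\delta_{K'}}$. Therefore the
displayed ratio is increasing in $\chi$, and Lemma~\ref{lem_GK} applies.
\end{proof}

Write points of $\R^d$ as $(y,t)\in\R^{d-1}\times\R$, and let
$\vartheta(y,t):=(y,-t)$. For a ball $S\subset\R^{d-1}$ centred at the origin, with
$(d-1)$-dimensional volume $|S|$, put
\begin{equation*}
 A_t:=\int_Sa(y,t)\,\dd y,\qquad V(t):=\frac{\BE(A_t-A_0)^2}{|S|}.
\end{equation*}
For any stationary process the triangle inequality gives $V(2t)\le4V(t)$. The next
proposition replaces $4$ by $2$.

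\begin{proposition}\label{prop_doubling}
There is a constant $C_1$, independent of $S$, such that under $P^+$ and under $P^-$
\begin{equation*}
 V(2t)\le2V(t)+C_1,\qquad t\ge r_1.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\Xi$ have distribution $P_W^\pm$, where $W$ is a sufficiently large ball
centred at the origin. Take an independent unit rate Poisson process in
$\R^{d-1}$, and let $\Phi$ consist of those of its points that have no other point
within distance $r_1$. The process $\Phi$ has an intensity $\alpha>0$. Its second
factorial moment density is at most $1$, and equals $\alpha^2$ at distances larger
than $2r_1$. Given $(\Xi,\Phi)$, choose independent signs $\varepsilon_y$,
$y\in\Phi\cap S$, where $\varepsilon_y=\pm1$ has probability $(1\pm\eta a(y,0))/2$.
Let $\cO$ be the $\sigma$-field generated by $\Phi$ and the signs, and put
\begin{equation*}
 \hat A:=\frac1{\alpha\eta}\sum_{y\in\Phi\cap S}\varepsilon_y.
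\end{equation*}
Then $\BE[\hat A\mid\Xi]=A_0$. Moreover $\V(\hat A\mid\Xi)\le C|S|$, because the signs
are bounded and pairs of points at distance more than $2r_1$ do not contribute to
this variance.

By Bayes' formula, the conditional distribution of $\Xi$ given $\cO$ is a measure
$\tilde P$ as in Lemma~\ref{lem_posterior}, with the points $x_i$ in the hyperplane
$\R^{d-1}\times\{0\}$. For $t\ge r_1$, both $A_t$ and $A_{-t}$ are decreasing
functions of $\Xi_{W\setminus U}$. Hence $\CV(A_t,A_{-t}\mid\cO)\ge0$. The reflection
$\vartheta$ preserves $P_W^\pm$ and each $a(y,0)$, so it preserves $\tilde P$. Hence
$\BE[A_t\mid\cO]=\BE[A_{-t}\mid\cO]$. Together, these facts give
\begin{equation*}
 \BE\bigl[(A_t-\hat A)(A_{-t}-\hat A)\bigm|\cO\bigr]
 \ge\bigl(\BE[A_t\mid\cO]-\hat A\bigr)^2\ge0.
\end{equation*}
We take expectations and evaluate the left-hand side by conditioning on $\Xi$. This
yields
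\begin{equation*}
 \BE\bigl[(A_t-A_0)(A_{-t}-A_0)\bigr]\ge-\BE\V(\hat A\mid\Xi)\ge-C|S|.
\end{equation*}
Let $W\uparrow\R^d$. By stationarity of $P^\pm$, the left-hand side tends to
$|S|\bigl(V(t)-V(2t)/2\bigr)$.
\end{proof}

\subsection{The infrared bound}

We can now state the main result.

\begin{theorem}\label{thm_ir}
Let $d\ge3$ and $\lambda,\beta>0$. For every phase at $(\lambda,\beta)$ there is a
function $g\colon\R^d\to[0,1]$, vanishing at infinity, such that
\begin{equation}\label{eq_ir}
 \int_{B_r}g(x)\,\dd x\le Cr^2,\qquad r>0,
\end{equation}
and, for all $p,q\in\NN$ and $K_1,\dots,K_{p+q}\in\cC$,
\begin{multline}\label{eq_decor}
 0\le\rho_{p+q}(K_1,\dots,K_{p+q})-\rho_p(K_1,\dots,K_p)\,\rho_q(K_{p+1},\dots,K_{p+q})\\
 \le\lambda^{p+q}\sum_{i\le p<j}g\bigl(z(K_i)-z(K_j)\bigr).
\end{multline}
For a radial model one can take $g(x)\le C|x|^{2-d}$. The constant $C$ is the same
for all phases with parameters in a given compact subset of $(0,\infty)^2$. Every
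phase is mixing.
\end{theorem}

\begin{remark}\rm
Inequality~\eqref{eq_decor} has the form of the decorrelation estimate
in~\cite[Theorem 3.4]{BHLV}. There the decay is exponential and the activity is
subcritical. Here the parameters are arbitrary, and the exponent $d-2$ is the one
that reflection positivity gives for the Ising model. By
Theorem~\ref{thm_critical}, no exponential bound can hold locally uniformly in the
parameters if the model has a phase transition.
\end{remark}

We prepare the proof with three lemmas on the covariance function
$\gamma(x):=\CV(a(0),a(x))$ of a phase. This function is non-negative by
association. It is also rotation invariant and continuous. By Bochner's theorem,
$\gamma(x)=\int e^{ik\cdot x}\,\sigma(\dd k)$ for a rotation invariant measure
$\sigma$ of mass at most $1$. The Fourier transform of the uniform distribution on
a sphere vanishes at infinity, so
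\begin{equation}\label{eq_atom}
 \lim_{|x|\to\infty}\gamma(x)=\sigma(\{0\}).
\end{equation}

\begin{lemma}\label{lem_gamma}
Every phase satisfies $\int_{B_r}\gamma(x)\,\dd x\le Cr^2$ for all $r>0$, and
$\gamma(x)\to0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
The inequality passes to limits, and by~\eqref{eq_atom} it implies the second
claim. So it suffices to prove it for $P^\pm$.

First we check that $\sigma(\{0\})=0$ for these two states. Under $P^-$, the
conditional mean of $a(0)$ given $\Xi_{W^c}$ is at most its mean $m_W$ under $P_W^-$.
Hence $\BE[a(0)a(x)]\le m_W\,\BE a(0)$ for large $|x|$, and letting $W\uparrow\R^d$
gives $\limsup_{|x|\to\infty}\gamma(x)\le0$. Under $P^+$ the same argument applies
to $1-a$.

Write $k=(k',k_d)$, and let $\hat\I_S$ be the Fourier transform of $\I_S$ in
$\R^{d-1}$. Then
\begin{equation}\label{eq_V}
 V(t)=2\int(1-\cos tk_d)\,\sigma_S(\dd k),\qquad
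 \sigma_S(\dd k):=\frac{|\hat\I_S(k')|^2}{|S|}\,\sigma(\dd k).
\end{equation}
The measure $\sigma$ is a mixture of uniform distributions on spheres. On each
hemisphere of radius $s$, the uniform distribution has density $Cs^{2-d}/|k_d|$ in
the coordinates $k'$. Where $|k_d|>1/t$, this is at most $Ct^{d-1}$. Since
$\int|\hat\I_S|^2\,\dd k'=(2\pi)^{d-1}|S|$, we get
\begin{equation}\label{eq_high}
 \sigma_S(\{|k_d|>1/t\})\le Ct^{d-1},
\end{equation}
uniformly in $S$.

Iterating Proposition~\ref{prop_doubling} gives
\begin{equation}\label{eq_iter}
 V(2^jr_1)\le2^j\bigl(V(r_1)+C_1\bigr),\qquad j\ge0.
\end{equation}
For $|s|\le1$ we have $s^2/4\le1-\cos s\le s^2/2$, and so
$1-\cos(s/4)\le(1-\cos s)/8$. Split the integral for $V(r_1)$ at $|k_d|=1/(4r_1)$.
By~\eqref{eq_high} and~\eqref{eq_iter},
\begin{equation*}
 V(r_1)\le\tfrac18V(4r_1)+C\le\tfrac12\bigl(V(r_1)+C_1\bigr)+C.
\end{equation*}
As $V(r_1)$ is finite, it is bounded by a constant independent of $S$. Hence
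$V(t)\le Ct$ for all $t=2^jr_1$ and all $S$.

For such a $t$, let $S$ have radius $t$, and consider the set
\begin{equation*}
 E_t:=\{k\mid 1/(2t)<|k|\le1/t,\ |k_d|\ge|k|/2\}.
\end{equation*}
On $E_t$ we have $|\hat\I_S(k')|\ge|S|\cos1$ and $1-\cos tk_d\ge1/64$.
So~\eqref{eq_V} gives $\sigma(E_t)\le Ct/|S|\le Ct^{2-d}$. By rotation invariance,
the same bound holds for the whole shell $\{1/(2t)<|k|\le1/t\}$. We sum over $j$,
using $d\ge3$ and $\sigma(\{0\})=0$. This gives
\begin{equation*}
 \sigma(B_s)\le Cs^{d-2}
\end{equation*}
for $s\le1/r_1$, and then for all $s>0$ because $\sigma$ has mass at most $1$.
Finally, since $\gamma\ge0$,
\begin{equation*}
 \int_{B_r}\gamma(x)\,\dd x\le e\int\gamma(x)e^{-|x|^2/r^2}\dd x
 =e\pi^{d/2}r^d\int e^{-r^2|k|^2/4}\,\sigma(\dd k)\le Cr^2.\qedhere
\end{equation*}
\end{proof}

The next lemma is a continuum version of the inequality of Messager and
Miracle-Sol\'e~\cite{MMS}. The folding argument follows the lattice
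case~\cite{MMS,Heg}; for particles, a similar construction underlies the algorithm
of~\cite{DK}.

\begin{lemma}\label{lem_mms}
In every phase of a radial model, $\gamma(x)$ is a non-increasing function of $|x|$.
\end{lemma}

\begin{proof}
Let $W$ be a ball centred at the origin, and represent $P_W^\pm$ by two species as
in Remark~\ref{rem_two}. Condition on the position of every particle up to the
reflection $\vartheta$. Give spin $+1$ to particles of the first species with
centre in the upper half-space and to particles of the second species with centre
in the lower half-space. Give spin $-1$ to all others. Under the Poisson reference
measure, the spins are independent and uniform.

Two unlike particles have equal spins exactly when they lie on opposite sides, in
which case their distance is the larger of its two possible values. So each factor
$e^{-\varphi(K,L)}$ depends only on whether the two spins agree, and is at least as
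large when they do. The conditional distribution of the spins is therefore
symmetric under a global flip and satisfies the FKG inequality~\cite{FKG}.

For $x$ in the upper half-space, $a(\vartheta x)-a(x)$ is an odd increasing function
of the spins. Hence $\BE[(a(\vartheta x)-a(x))(a(\vartheta y)-a(y))]\ge0$ for $x,y$ in
the upper half-space. In the limit this reads $\gamma(x-y)\ge\gamma(x-\vartheta y)$.
Now take $x$ and $y$ on the $d$th coordinate axis.
\end{proof}

We will use an observation of Newman~\cite{Newman}. If $f_1,\dots,f_p$ are
increasing with values in $[0,1]$, then $\sum_if_i-\prod_if_i$ is increasing. So, for
an associated distribution and a second such family $f'_1,\dots,f'_q$,
\begin{equation}\label{eq_newman}
 \CV\Bigl(\prod_if_i,\prod_jf'_j\Bigr)\le\sum_{i,j}\CV(f_i,f'_j).
\end{equation}
The same holds if all functions are decreasing. Fix points $y_1,\dots,y_m$ such that
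$U:=\bigcup_iB(y_i,r_0)$ contains $B_{2R}$.

\begin{lemma}\label{lem_compare}
Let $f$ and $f'$ be increasing with values in $[0,1]$, where $f$ is
$B(x,2R)$-local and $f'$ is $B(x',2R)$-local. Then, in every phase,
\begin{equation*}
 \CV(f,f')\le e^{2\lambda|U|}\sum_{i,j=1}^m\gamma(x-x'+y_i-y_j).
\end{equation*}
\end{lemma}

\begin{proof}
We work first under $P_W^\pm$ with $W$ large. By~\eqref{eq_cond} and
Lemma~\ref{lem_GK},
\begin{equation*}
 \psi:=\BE[f'\mid\Xi_{U+x}]-\BE[f'\mid\Xi_{U+x}=0]\ge0.
\end{equation*}
With $I_x:=\I\{\Xi_{U+x}\ne0\}$, we obtain from~\eqref{eq_density} that
\begin{equation*}
 \CV(f,f')=\CV(f,\psi)\le\BE\psi=\frac{\CV(I_x,f')}{P_W^\pm(\Xi_{U+x}=0)}
 \le e^{\lambda|U|}\CV(I_x,f').
\end{equation*}
The same argument gives $\CV(f',I_x)\le e^{\lambda|U|}\CV(I_{x'},I_x)$. Both
inequalities pass to phases. Since $1-I_x=\prod_ia(x+y_i)$, the claim follows
from~\eqref{eq_newman}.
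\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ir}]
Define
\begin{equation*}
 g(x):=\min\Bigl\{1,\ \I\{|x|\le2R\}+e^{2\lambda|U|}\sum_{i,j=1}^m\gamma(x+y_i-y_j)\Bigr\}.
\end{equation*}
By Lemma~\ref{lem_gamma}, $g$ vanishes at infinity and satisfies~\eqref{eq_ir}. In
the radial case, Lemma~\ref{lem_mms} gives $\gamma(x)\,|B_{|x|}|\le C|x|^2$, whence
$g(x)\le C|x|^{2-d}$.

Let $\kappa_{p+q}$, $\kappa_p$ and $\kappa_q$ denote the products in~\eqref{eq_rho}
for the three correlation functions in~\eqref{eq_decor}. As $\kappa$ is increasing,
$\kappa_{p+q}\ge\kappa_p\kappa_q$, and association gives the lower bound. The upper
bound is trivial if $|z(K_i)-z(K_j)|\le2R$ for some $i\le p<j$. Otherwise
$\kappa_{p+q}=\kappa_p\kappa_q$, and the difference in~\eqref{eq_decor} equals
$\lambda^{p+q}\CV(\kappa_p,\kappa_q)$. Now apply~\eqref{eq_newman} and
Lemma~\ref{lem_compare}.

Finally, let $W$ be bounded, let $E$ be a $W$-local event and let $E'$ be a
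$(W+x)$-local event. The functions $N_W\pm\I_E$ and $N_{W+x}\pm\I_{E'}$ are
increasing. So, for large $|x|$,
\begin{equation*}
 |\CV(\I_E,\I_{E'})|\le\CV(N_W,N_{W+x})\le\lambda^2\int_W\int_{W+x}g(y-y')\,\dd y'\,\dd y.
\end{equation*}
The right-hand side tends to zero as $|x|\to\infty$, so the phase is mixing.
\end{proof}

\section{Fluctuations and the phase diagram}
\label{sec_appl}

\subsection{Variance of $U$-statistics}

Let $h\colon\cC^k\to\R$ be bounded, symmetric and translation invariant, and let it
vanish whenever two of the centres are more than some $r_h$ apart. With $W_n$ the
centred cube of volume $n$, consider, as in~\cite{BHLV},
\begin{equation*}
 F_n:=F(\Xi_{W_n}),\qquad F(\xi):=\sum_{\{K_1,\dots,K_k\}\subset\xi}h(K_1,\dots,K_k).
\end{equation*}

\begin{corollary}\label{cor_U}
Suppose that $h$ is not $\mu^k$-almost everywhere zero. In every phase there is a
constant $C_h$ such that, for all large $n$,
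\begin{equation*}
 C_h^{-1}n\le\V F_n\le C_h\,n^{1+2/d}.
\end{equation*}
\end{corollary}

\begin{proof}
Since $\rho_p\le\lambda^p$, pairs of $k$-sets with a common particle contribute
$O(n)$ to $\BE F_n^2$. The rest of the variance is
$(k!)^{-2}\int(h\otimes h)(\rho_{2k}-\rho_k\otimes\rho_k)\,\dd\mu^{2k}$, with all
centres in $W_n$. By~\eqref{eq_decor} and~\eqref{eq_ir}, this is $O(n\cdot n^{2/d})$.

The lower bound uses the usual conditioning argument; cf.~\cite{XY}. Choose a cube
$U$ such that $F$ has positive variance under $\Pi_U$. Place of order $n$
translates $U_i$ of $U$ in $W_n$, at mutual distances larger than $\max\{r_h,2R\}$.
Given the configuration outside these cubes, the $\Xi_{U_i}$ are independent, and
$F_n$ is a sum of functions of the individual $\Xi_{U_i}$. By~\eqref{eq_density},
with probability bounded below there is no outside centre within distance $r_h$ of
$U_i$. The $i$th summand is then $F(\Xi_{U_i})$, and its conditional variance is
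bounded below, again by~\eqref{eq_density}.
\end{proof}

\subsection{Stability of phase coexistence}

For the Ising chain with inverse square interaction, the coexistence line ends at
a point where the two phases are still distinct~\cite{ACCN}. The next theorem
excludes such an ending with two phases for our processes. As in~\cite{ADS}, the
infrared bound enters by ruling out long-range order in limits of pure states.

\begin{theorem}\label{thm_stable}
Let $\rho^-(\lambda_0,\beta_0)<\rho<\rho^+(\lambda_0,\beta_0)$, and suppose that no
mixing Gibbs state at $(\lambda_0,\beta_0)$ has intensity $\rho$. Then there are
$\epsilon>0$ and a continuous function $\lambda(\cdot)$ with
$\lambda(\beta_0)=\lambda_0$ such that
\begin{equation*}
 \rho^-(\lambda(\beta),\beta)<\rho-\epsilon,\qquad
 \rho^+(\lambda(\beta),\beta)>\rho+\epsilon,\qquad|\beta-\beta_0|<\epsilon.
\end{equation*}
\end{theorem}

A suitable $\rho$ exists at every point of non-uniqueness with at most countably
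many ergodic Gibbs states.

\begin{proof}
We have $\lambda e^{-\beta|B_R|}\le\rho^\pm\le\lambda$. By Lemma~\ref{lem_pm}(iii),
$\lambda(\beta):=\inf\{\lambda\mid\rho^+(\lambda,\beta)\ge\rho\}$ is the unique activity
with $\rho^-\le\rho\le\rho^+$. This function is locally bounded away from $0$ and
$\infty$ and has a closed graph, so it is continuous. If no $\epsilon$ works, there
are $\beta_n\to\beta_0$ and states $P_n\in\{P^+,P^-\}$ at $(\lambda(\beta_n),\beta_n)$
whose intensities tend to $\rho$. A subsequence converges to a phase at
$(\lambda_0,\beta_0)$ with intensity $\rho$. By Theorem~\ref{thm_ir} this phase is
mixing, contrary to the assumption.
\end{proof}

\subsection{A critical point}

Let $\cT\subset(0,\infty)^2$ be the set of parameters with $P^+\ne P^-$. We measure
the range of the correlations in a phase $P$ by the moment
\begin{equation*}
 M(P):=\int|x|^{2d-2}\,G(x)\,\dd x\in[0,\infty].
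\end{equation*}
With $N:=N_{W_1}$, we measure the influence of the boundary by
\begin{equation*}
 \delta(r):=\int N\,\dd P_{B_r}^+-\int N\,\dd P_{B_r}^-,\qquad r\ge\sqrt d.
\end{equation*}

\begin{theorem}\label{thm_critical}
Let $d\ge3$ and assume that $\cT\ne\emptyset$, as is the case for every radial
model. Then $\lambda+\beta$ attains its minimum over the closure of $\cT$ at some
$(\lambda_c,\beta_c)\in(0,\infty)^2$. There are a phase $P_c$ at this point,
parameters $(\lambda_n,\beta_n)\to(\lambda_c,\beta_c)$, and two distinct phases
$P_n\preceq P_n'$ at each $(\lambda_n,\beta_n)$, all of them mixing, such that
\begin{equation}\label{eq_merge}
 P_n\to P_c,\qquad P'_n\to P_c,\qquad M(P_n)+M(P_n')\to\infty.
\end{equation}
Moreover, exactly one of the following holds at $(\lambda_c,\beta_c)$.
\begin{itemize}
\item[\rm(a)] The Gibbs state is unique, and $\limsup_{r\to\infty}r^d\delta(r)>0$.
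\item[\rm(b)] We have $\rho^-<\rho^+$, and every $\rho\in[\rho^-,\rho^+]$ is the
intensity of a mixing phase $P_\rho$. All but countably many of these phases have
$M(P_\rho)=\infty$.
\end{itemize}
\end{theorem}

We need two lemmas. The first says that coexisting phases with nearly equal
intensities cannot both have short-range correlations.

\begin{lemma}\label{lem_close}
There are constants $c_2,\Delta_0>0$ with the following property. If $P\preceq P'$
are phases at the same parameters and their intensities satisfy
$0<\Delta:=\rho'-\rho\le\Delta_0$, then $M(P)+M(P')\ge c_2\Delta^{-1/(d-1)}$.
\end{lemma}

\begin{proof}
The function $f(\xi):=\lambda\int\kappa(K,\xi)\,\BQ(\dd K)$ is increasing and
$B_{2R}$-local, with values in $[0,\lambda]$. Its means under $P$ and $P'$ are $\rho$
and $\rho'$. Let $r\ge2R$ and $A:=B_{r+2R}\setminus B_r$. The conditional mean $\psi$
of $f$ given $\Xi_{B_r^c}$ is the same $A$-local function under $P$ and $P'$. It takes
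values in $[0,\lambda]$, so $\lambda N_A-\psi$ is increasing. By association and the
GNZ equation,
\begin{equation*}
 \V\psi=\CV(f,\psi)\le\lambda\CV(f,N_A)=\lambda\int_AG(x)\,\dd x
\end{equation*}
under $P$, and likewise under $P'$ with its pair correlation function $G'$.

Suppose that $|A|\Delta\le1/2$, and let $E:=\{\psi>(\rho+\rho')/2\}$. By
Lemma~\ref{lem_pm}(ii) and Chebyshev's inequality,
\begin{equation*}
 \frac12\le P(E)+P'(E^c)\le\frac{4\lambda}{\Delta^2}\int_A\bigl(G(x)+G'(x)\bigr)\,\dd x.
\end{equation*}
This applies to all $r\in2R\,\NN$ up to a constant multiple of $\Delta^{-1/(d-1)}$.
Multiply by $r^{2d-2}$ and sum over these $r$. For small $\Delta$, this bounds
$M(P)+M(P')$ from below by a constant times
$\Delta^2\Delta^{-(2d-1)/(d-1)}=\Delta^{-1/(d-1)}$.
\end{proof}

The second lemma adapts arguments of Holley~\cite{Holley} and of Martinelli and
Olivieri~\cite{MO} to the two-component Gibbs sampler of~\cite{HLM}.

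\begin{lemma}\label{lem_boundary}
The product $\lambda\beta$ is bounded away from zero on $\cT$. At every point of the
closure of $\cT$ that does not belong to $\cT$, we have
$\limsup_{r\to\infty}r^d\delta(r)>0$.
\end{lemma}

\begin{proof}
Define a Markov chain $(\xi_t)_{t\ge0}$ as follows. At step $t$, take new
independent Poisson processes with intensity measures $\beta\mu'$ and $\lambda\mu$,
with uniform marks in $[0,1]$. Let $\zeta_t$ consist of the particles $L$ of the
first process whose mark is below $u(L,\xi_{t-1})$. Let $\xi_t$ consist of the
particles $K$ of the second whose mark is below
$\exp[-\int\varphi(K,L)\,\zeta_t(\dd L)]$. The update preserves the order of
configurations and has range $2R$. We run all chains with the same Poisson
processes.

The \emph{$(W,b)$-chain} uses $b\,u$ in place of $u$ and keeps only the particles $K$
with centre in $W$. By Remark~\ref{rem_two}, $P_W^b$ is invariant for it. It
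converges to $P_W^b$, because at each step the second Poisson process has no centre
in $W$ with a fixed positive probability. Letting $W\uparrow\R^d$, we see that
$P^\pm$ are invariant for the full chain. On $W$, the full chain stays above the
$(W,1)$-chain and below the $(W,b_W)$-chain if these inequalities hold initially.

Let $\xi^\downarrow$ be the chain started with $\xi_0=0$, and $\xi^\uparrow$ the chain
started with $\zeta_1=0$. For $t\ge1$ they enclose every other full chain. Put
$e(t):=\BE[N(\xi_t^\uparrow)-N(\xi_t^\downarrow)]$. This depends only on the Poisson
processes in a bounded region, so it is continuous in $(\lambda,\beta)$. By the
preceding remarks,
\begin{equation}\label{eq_e}
 e(1)\le\lambda\beta|B_R|,\qquad e(t)\ge\rho^+-\rho^-,\qquad
 \limsup_{t\to\infty}e(t)\le\inf_r\delta(r)=\rho^+-\rho^-.
\end{equation}
We claim that
\begin{equation}\label{eq_MO}
 e(2t)\le|B_r|\,e(t)^2+\delta(r)\,\I\{r<\sqrt d+2Rt\},\qquad r\ge\sqrt d.
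\end{equation}
The event that $\xi_t^\uparrow$ and $\xi_t^\downarrow$ differ on $B_r$ has probability at
most $|B_r|e(t)$. On this event we enclose both chains by extreme chains restarted
at time $t$, which are independent of the event. This gives the first term. On the
complementary event, the chains agree on $W_1$ at time $2t$ if $r\ge\sqrt d+2Rt$.
For smaller $r$, let $\xi^*$ be a stationary chain with distribution $P^+$. At time
$t$, start the $(B_r,1)$-chain and the $(B_r,b_{B_r})$-chain from $(\xi_t^*)_{B_r}$.
These two chains are always ordered, and on the complementary event they enclose
$\xi^\downarrow$ and $\xi^\uparrow$ on $B_r$. Their initial distribution lies between
$P_{B_r}^-$ and $P_{B_r}^+$. So the first stays stochastically above $P_{B_r}^-$ and
the second below $P_{B_r}^+$. This proves~\eqref{eq_MO}.

Choose $C_0=C_0(d,R)$ with $|B_{\sqrt d+2Rt}|\le C_0t^d$ for $t\ge1$, and put
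$x_t:=2^dC_0t^de(t)$. By~\eqref{eq_MO}, $x_{2t}\le x_t^2$. If $x_t<1$ for some $t$,
then $\rho^+=\rho^-$ by~\eqref{eq_e}, and $P^+=P^-$ by Lemma~\ref{lem_pm}(ii). So on
$\cT$ we have $x_t\ge1$ for all $t$. The case $t=1$ gives the first assertion. By
continuity, $x_t\ge1$ also holds on the closure of $\cT$.

At a point of the closure outside $\cT$, we have $e(t)\to0$ by~\eqref{eq_e}. Since
$x_t\ge1$, there are arbitrarily large $t$ with $e(2t)\ge2^{-d-1}e(t)$. For these
$t$, define $r$ by $|B_r|e(t)=2^{-d-2}$. Then $r\to\infty$, and~\eqref{eq_MO} gives
$\delta(r)\ge2^{-d-2}e(t)=4^{-d-2}/|B_r|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_critical}]
The point $(\lambda_c,\beta_c)\in(0,\infty)^2$ exists by the first assertion of
Lemma~\ref{lem_boundary}. All phases are mixing by Theorem~\ref{thm_ir}.

Suppose first that $(\lambda_c,\beta_c)\notin\cT$, and let $P_c$ be the unique Gibbs
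state. Then (a) holds by Lemma~\ref{lem_boundary}. Choose
$(\lambda_n,\beta_n)\in\cT$ converging to $(\lambda_c,\beta_c)$, and let $P_n,P_n'$ be
the states $P^-,P^+$ at these parameters. Every subsequential limit is a Gibbs
state and hence equals $P_c$. So the difference of the intensities is positive and
tends to zero, and Lemma~\ref{lem_close} gives~\eqref{eq_merge}.

Suppose next that $(\lambda_c,\beta_c)\in\cT$, so that $\rho^-<\rho^+$ there. For large
$j$, consider the segment from $(\lambda_c-1/j,\beta_c)$ to
$(\lambda_c,\beta_c-1/j)$. By minimality, the Gibbs state is unique at each of its
points. By Lemma~\ref{lem_pm}, this state increases stochastically along the
segment, and its intensity varies continuously from a value at most $\rho^-$ to a
value at least $\rho^+$. So for each $\rho\in[\rho^-,\rho^+]$ there is a state
$P_{j,\rho}$ on the segment with intensity $\rho$, and these states are increasing in
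$\rho$.

Pass to a subsequence along which $P_{j,\rho}$ converges for all $\rho$ in a countable
dense set. For each $\rho$, let $P_\rho$ be a limit point along this subsequence. It
is a phase at $(\lambda_c,\beta_c)$ with intensity $\rho$. If $\rho<\rho'$, comparison
with an intermediate value from the dense set shows that $P_\rho\preceq P_{\rho'}$.
By Lemma~\ref{lem_close}, for each $m\in\NN$ the points of
$\{\rho\mid M(P_\rho)\le m\}$ are uniformly separated, so this set is finite. This
proves (b). To obtain~\eqref{eq_merge}, keep the parameters fixed, take an interior
value $\rho$, and put $P_n:=P_c:=P_\rho$ and $P_n':=P_{\rho+1/n}$ for large $n$. Then
apply Lemma~\ref{lem_pm}(ii) and Lemma~\ref{lem_close}.
\end{proof}

\section{Concluding remarks}

Several questions about the critical point remain open. We have not excluded
alternative (b) of Theorem~\ref{thm_critical}. We have shown that the moment $M$
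diverges, but not that the integral $\int G$, and with it the compressibility,
diverges. Nor have we shown that $\lambda_c=\beta_c$ for the Widom--Rowlinson model.
This would follow from the conjecture that the Gibbs state is unique whenever
$\lambda\ne\beta$; see~\cite{DH}.

The proof of Theorem~\ref{thm_ir} uses the attractive nature of the one-component
process in an essential way, so it does not apply to hard spheres. The doubling
inequality needs only one reflection symmetry besides stationarity, and it also
holds in the plane. Full isotropy and the assumption $d\ge3$ enter in
Lemma~\ref{lem_gamma}.

\begin{thebibliography}{99}

\bibitem{ACCN}
Aizenman, M., Chayes, J.T., Chayes, L., Newman, C.M. (1988).
Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models.
{\em J. Stat. Phys.} {\bf 50}, 1--40.

\bibitem{ADS}
Aizenman, M., Duminil-Copin, H., Sidoravicius, V. (2015).
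Random currents and continuity of Ising model's spontaneous magnetization.
{\em Comm. Math. Phys.} {\bf 334}, 719--742.

\bibitem{BvL}
Baddeley, A.J., van Lieshout, M.N.M. (1995).
Area-interaction point processes.
{\em Ann. Inst. Statist. Math.} {\bf 47}, 601--619.

\bibitem{BHLV}
Bene\v{s}, V., Hofer-Temmel, C., Last, G., Ve\v{c}e\v{r}a, J. (2019).
Decorrelation of a class of Gibbs particle processes and asymptotic properties of $U$-statistics.
arXiv:1903.06553.

\bibitem{BL}
Betsch, S., Last, G. (2023).
On the uniqueness of Gibbs distributions with a non-negative and subcritical pair potential.
{\em Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 59}, 706--725.

\bibitem{CCK}
Chayes, J.T., Chayes, L., Koteck\'y, R. (1995).
The analysis of the Widom--Rowlinson model by stochastic geometric methods.
{\em Comm. Math. Phys.} {\bf 172}, 551--569.

\bibitem{DH}
Dereudre, D., Houdebert, P. (2018).
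Sharp phase transition for the continuum Widom--Rowlinson model.
arXiv:1807.04988.

\bibitem{DK}
Dress, C., Krauth, W. (1995).
Cluster algorithm for hard spheres and related systems.
{\em J. Phys. A} {\bf 28}, L597--L601.

\bibitem{FKG}
Fortuin, C.M., Kasteleyn, P.W., Ginibre, J. (1971).
Correlation inequalities on some partially ordered sets.
{\em Comm. Math. Phys.} {\bf 22}, 89--103.

\bibitem{FSS}
Fr\"ohlich, J., Simon, B., Spencer, T. (1976).
Infrared bounds, phase transitions and continuous symmetry breaking.
{\em Comm. Math. Phys.} {\bf 50}, 79--95.

\bibitem{GH}
Georgii, H.-O., H\"aggstr\"om, O. (1996).
Phase transition in continuum Potts models.
{\em Comm. Math. Phys.} {\bf 181}, 507--528.

\bibitem{GK}
Georgii, H.-O., K\"uneth, T. (1997).
Stochastic comparison of point random fields.
{\em J. Appl. Probab.} {\bf 34}, 868--881.

\bibitem{GJMPPS}
G\"obel, A., Jenssen, M., Michelen, M., Pappik, M., Perkins, W., Schiller, L. (2026).
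Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps.
arXiv:2606.28009.

\bibitem{HLM}
H\"aggstr\"om, O., van Lieshout, M.N.M., M{\o}ller, J. (1999).
Characterization results and Markov chain Monte Carlo algorithms including exact simulation for some spatial point processes.
{\em Bernoulli} {\bf 5}, 641--658.

\bibitem{Heg}
Hegerfeldt, G.C. (1977).
Correlation inequalities for Ising ferromagnets with symmetries.
{\em Comm. Math. Phys.} {\bf 57}, 259--266.

\bibitem{HOS}
Hirsch, C., Otto, M., Svane, A.M. (2026).
Normal and Poisson approximation for Gibbs point processes with pair potentials.
arXiv:2601.18695.

\bibitem{Holley}
Holley, R. (1985).
Possible rates of convergence in finite range, attractive spin systems.
{\em Contemp. Math.} {\bf 41}, 215--234.

\bibitem{JGMC}
Johnson, G., Gould, H., Machta, J., Chayes, L.K. (1997).
Monte Carlo study of the Widom--Rowlinson fluid using cluster methods.
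{\em Phys. Rev. Lett.} {\bf 79}, 2612--2615.

\bibitem{LM}
Lebowitz, J.L., Monroe, J.L. (1972).
Inequalities for higher order Ising spins and for continuum fluids.
{\em Comm. Math. Phys.} {\bf 28}, 301--311.

\bibitem{MO}
Martinelli, F., Olivieri, E. (1994).
Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case.
{\em Comm. Math. Phys.} {\bf 161}, 447--486.

\bibitem{MMS}
Messager, A., Miracle-Sol\'e, S. (1977).
Correlation functions and boundary conditions in the Ising ferromagnet.
{\em J. Stat. Phys.} {\bf 17}, 245--262.

\bibitem{MP}
Michelen, M., Perkins, W. (2023).
Analyticity for classical gasses via recursion.
{\em Comm. Math. Phys.} {\bf 399}, 367--388.

\bibitem{Newman}
Newman, C.M. (1980).
Normal fluctuations and the FKG inequalities.
{\em Comm. Math. Phys.} {\bf 74}, 119--128.

\bibitem{Ruelle}
Ruelle, D. (1971).
Existence of a phase transition in a continuous classical system.
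{\em Phys. Rev. Lett.} {\bf 27}, 1040--1041.

\bibitem{Sakai}
Sakai, A. (2007).
Lace expansion for the Ising model.
{\em Comm. Math. Phys.} {\bf 272}, 283--344.

\bibitem{SY}
Schreiber, T., Yukich, J.E. (2013).
Limit theorems for geometric functionals of Gibbs point processes.
{\em Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 49}, 1158--1182.

\bibitem{WR}
Widom, B., Rowlinson, J.S. (1970).
New model for the study of liquid--vapor phase transitions.
{\em J. Chem. Phys.} {\bf 52}, 1670--1684.

\bibitem{XY}
Xia, A., Yukich, J.E. (2015).
Normal approximation for statistics of Gibbsian input in geometric probability.
{\em Adv. in Appl. Probab.} {\bf 47}, 934--972.

\end{thebibliography}
\end{document}
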